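\documentclass[letterpaper,10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\ep}{\epsilon}
\newcommand{\Ga}{\Gamma}

\begin{document}
\title{On Furstenberg measures with critical entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Furstenberg measure of a finitely supported, non-elementary random walk on $\PSL_2(\R)$ is singular when the entropy of the walk equals twice its Lyapunov exponent. For discrete groups this is the singularity conjecture, proved recently by B\'enard. We treat all other groups, with no assumption of symmetry, freeness or separation. This answers a question about the critical case and completes the classification of absolutely continuous Furstenberg measures for exponentially separated walks.
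\end{abstract}

\maketitle

\section{Introduction}

This paper is about the absolute continuity of stationary measures for random products of M\"obius maps. Let $\mu$ be a finitely supported probability measure on $\PSL_2(\R)$ whose support generates a non-elementary group $\Ga$. There is a unique $\mu$-stationary probability measure $\nu$ on the projective line, called the Furstenberg measure. Its size is governed by the entropy $h$ of the random walk and by the Lyapunov exponent $\chi$. The dimension of $\nu$ is at most $h/2\chi$ (see \cite{Led,KLP}), so $\nu$ is singular when $h<2\chi$. Hochman and Solomyak \cite{HS} showed that the dimension equals $\min\{1,h/2\chi\}$ under exponential separation, which holds for instance when the matrices have algebraic entries. Absolutely continuous examples were found in \cite{BPS,Bou,Kit}, and it was proved recently in \cite{AC} that exponential separation and $h>2\chi$ imply absolute continuity. That paper asks what happens when $h=2\chi$ \cite[Section 5, Question 2]{AC}. Dimension estimates cannot decide this, since $\nu$ may then have dimension one.

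Two kinds of walks are already understood. If $\Ga$ is discrete then $h\le2\chi$ automatically, and the question is the singularity conjecture of Kaimanovich and Le Prince \cite{KLP}. It was proved by B\'enard \cite{Ben}; we take the statement from \cite{JS}.

{\bf Theorem (B\'enard).\ }\emph{If the support of a finitely supported measure generates a Zariski dense discrete subgroup of $\PSL_2(\R)$, then its Furstenberg measure is singular.}

If $\Ga$ is dense and the support of $\mu$ generates $\Ga$ \emph{as a semigroup}, the answer can be read off from classical results. An absolutely continuous $\nu$ with $h=2\chi$ would be the Poisson boundary, on which $\Ga$ acts amenably \cite{Z78}, whereas a dense subgroup does not act amenably on the circle \cite{CG,Z87}.

This argument does not apply to one-sided walks, such as iterated function systems of M\"obius maps with overlaps. For these the density of $\nu$ could vanish on a set of positive measure, and the walk sees only a small part of $\Ga$. Some use must also be made of non-linearity: the maps $x/2$ and $(x+1)/2$ with equal weights have $h=2\chi$ and give Lebesgue measure on $[0,1]$. Our result covers every non-elementary walk.

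{\bf Theorem.\ }\emph{Let $\mu$ be a finitely supported probability measure on $\PSL_2(\R)$ whose support generates a non-elementary group. If $h\le 2\chi$, then the Furstenberg measure is singular.}

We prove this for every $\Ga$ which is not a lattice (Theorem \ref{main}). For lattices it is B\'enard's theorem, which is not used elsewhere.

Here is an outline. Suppose that $\nu$ has a density, positive exactly on a set $A$, and that $h\le2\chi$. The real limit point of the walk then determines its limit point over every other local field. As a consequence, distinct copies of $A$ made by the walk cannot pile up almost exactly on top of each other. We deduce that a path of the walk cannot travel a long way while staying very close to the boundary of the hyperbolic plane. So all paths ending in a suitable interval must pass through one finite set, and a large family of blow-ups of $\nu$ lies in a finite-dimensional space. On the other hand, by the Lebesgue differentiation theorem these blow-ups approach the functions $(x-y)^{-2}$ for infinitely many $y$, and such functions are linearly independent.

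The argument uses the topology of the plane, and we do not know whether the corresponding statement holds in $\PSL_2(\mathbb{C})$.

\medskip
\noindent\emph{Example.} Let $\lambda=3-2\sqrt2$, and give weights $p$ and $1-p$ to the matrices
\[
\begin{pmatrix}1+\lambda^2&\lambda\\ \lambda&1\end{pmatrix},\qquad
\begin{pmatrix}1&\lambda\\ \lambda&1+\lambda^2\end{pmatrix}.
\]
These are the two products of the elementary matrices with off-diagonal entry $\lambda$. They generate a free group because the Galois conjugate of $\lambda$ exceeds $2$. Hence $h=-p\log p-(1-p)\log(1-p)$. The column sums give $\log(1+\lambda)\le\chi\le\log(1+\lambda+\lambda^2)<\frac12\log2$. As $\chi$ is continuous in $p$, there is $p\in(0,1/2)$ with $h=2\chi$. For this $p$ the measure $\nu$ has dimension one by \cite{HS}, and it is singular.

\section{Overlaps of a walk with critical entropy}\label{sec2}

We begin with notation. The group $G=\PSL_2(\R)$ acts on the upper half-plane $\Hy$, with hyperbolic metric $d$, and on $\partial\Hy=\R\cup\{\infty\}$. We write $m$ for the harmonic measure on $\partial\Hy$ seen from the point $i$, and $|E|$ for the Lebesgue measure of $E\subset\R$.

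Let $\mu$ have finite support $S$. Let $\Ga$ be the group and $\Ga^+$ the semigroup with identity generated by $S$. We assume that $\Ga$ is \emph{non-elementary}, that is, it has no finite orbit in $\Hy\cup\partial\Hy$. Then $\Ga$ contains a free group of rank two. Let $(s_n)_{n\in\mathbb{Z}}$ be independent with law $\mu$, let $w_n=s_1\cdots s_n$, and put
\[
h=\lim_{n\to\infty}\frac1nH(w_n),\qquad \chi=\lim_{n\to\infty}\frac1n\E\log\|w_n\|,
\]
where $H$ is Shannon entropy. We use the following facts, due to Furstenberg (see \cite[Chapter 4]{BQ}). The limits
\[
X_n=\lim_{l\to\infty}s_{n+1}\cdots s_{n+l}\,i\in\partial\Hy
\]
exist almost surely. Their common law $\nu$ is the unique probability measure with $\nu=\sum_s\mu(s)\,s\nu$, and it has no atoms. Moreover
\begin{equation}\label{furst}
2\chi=-\E\log s_1'(X_1),
\end{equation}
where the derivative is taken with respect to $m$. By uniqueness, $\nu$ is either absolutely continuous or singular.

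\begin{theorem}\label{main}
Suppose that $\Ga$ is non-elementary and is not a lattice in $G$. If $\nu$ is absolutely continuous, then $h>2\chi$.
\end{theorem}

We argue by contradiction, through a series of lemmas. Until the end of the proof we assume that
\begin{equation}\label{standing}
\Ga\text{ is not a lattice},\qquad \nu=\rho\,m,\qquad h\le2\chi .
\end{equation}
Let $A=\{\rho>0\}$. Inclusions and equalities between subsets of $\partial\Hy$ are understood up to null sets. Stationarity gives $sA\subset A$ for $s\in S$.

Let $\mathcal O\subset\R$ be the ring generated by the entries of the matrices representing $S$. An embedding $\sigma$ of $\mathcal O$ in a local field $K$ induces an embedding of $\Ga$ in $\PSL_2(K)$, which we also call $\sigma$. The first lemma is a form of the entropy criterion of Kaimanovich and Vershik \cite{KV}.

\begin{lemma}\label{conj}
If $\sigma(\Ga)$ is unbounded, there is a measurable map $\xi:A\to\mathbb{P}^1(K)$ such that $\xi(sx)=\sigma(s)\xi(x)$ for all $s\in S$ and almost all $x\in A$, and $m(\xi^{-1}(p))=0$ for every point $p$.
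\end{lemma}

\begin{proof}
The semigroup $\sigma(\Ga^+)$ is unbounded, since otherwise its closure would be a compact group. It has no finite orbit in $\mathbb{P}^1(K)$, since $\Ga$ is not virtually solvable. By Furstenberg's theorem over $K$ \cite[Section 4.2]{BQ}, there is a measurable function $\Phi$ such that the points $\Xi_n=\Phi(s_{n+1},s_{n+2},\ldots)\in\mathbb{P}^1(K)$ satisfy $\Xi_0=\sigma(s_1)\Xi_1$ and have a law without atoms. It is enough to show that $\Xi_0$ is almost surely a function of $X_0$.

Write $I$ for mutual information, and let $Z_n$ be either $X_n$ or $(X_n,\Xi_n)$. Then $Z_0=w_nZ_n$, and $Z_n$ is independent of $s_1,\ldots,s_n$. By the chain rule,
\[
n\,I(s_1;Z_0)=I(s_1,\ldots,s_n;Z_0)=I(w_n;Z_0)\le H(w_n).
\]
So $I(s_1;Z_0)\le h$ in both cases. On the other hand,
\[
I(s_1;X_0)=\E\log\frac{d(s_1\nu)}{d\nu}(X_0)=\E\big[\log\rho(X_1)-\log\rho(X_0)-\log s_1'(X_1)\big].
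\]
The whole integrand is integrable and the last term is bounded, so the difference $\log\rho(X_1)-\log\rho(X_0)$ is integrable. Its mean is zero by the ergodic theorem, because $(\log\rho(X_n)-\log\rho(X_0))/n\to0$ in probability. Thus $I(s_1;X_0)=2\chi$ by (\ref{furst}), and
\[
I(s_1,\ldots,s_n;\Xi_0\mid X_0)\le nh-2n\chi\le0
\]
for all $n$. Given $X_0$, the point $\Xi_0$ is therefore independent of the sequence $(s_n)_{n\ge1}$. Since it is also a function of that sequence, it is a function of $X_0$.
\end{proof}

We quote an algebraic lemma \cite[Lemma 2.1]{BrG}.

\begin{lemma}[Breuillard--Gelander]\label{BrG}
Let $\mathcal O$ be a finitely generated integral domain and let $\mathcal I\subset\mathcal O$ be infinite. Then $\mathcal O$ has an embedding in a local field under which $\mathcal I$ is unbounded.
\end{lemma}

\begin{definition}
For $u\in\Ga$, the \emph{domain} $D_u$ is the set of points $x$ for which one can write $u=t_l\cdots t_1$, with $t_j\in S\cup S^{-1}$, so that all the points $x,\ t_1x,\ \ldots,\ t_l\cdots t_1x$ lie in $A$.
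\end{definition}

Any map $\xi$ from Lemma \ref{conj} satisfies $\xi(ux)=\sigma(u)\xi(x)$ for almost all $x\in D_u$.

Let $\Delta$ be the group generated by $\{s\in S: sA=A\}$, and let $\Ga^*$ be the semigroup generated by $\Ga^+$ and $\Delta$. For $g\in\Ga^*$ we have $D_g=A$ and $D_{g^{-1}}=gA$. By composing such elements we get the following, for $w\in\Ga^+$ and $f,g\in w^{-1}\Ga^*$:
\begin{align}
D_u&\supset A\cap u^{-1}A&&\text{if }u=f^{-1}g,\label{dom1}\\
D_u&\supset A\cap u^{-1}A\cap fA&&\text{if }u=gf^{-1}.\label{dom2}
\end{align}
Indeed, write $f=w^{-1}f_0$ and $g=w^{-1}g_0$. For (\ref{dom1}) apply $g_0$ and then $f_0^{-1}$. For (\ref{dom2}) apply $w$, $f_0^{-1}$, $g_0$ and $w^{-1}$ in this order.

The next lemma is a local version of the non-amenability theorem of \cite{CG,Z87}.

\begin{lemma}\label{finite}
For each $\delta>0$, a compact subset of $G$ contains only finitely many $u\in\Ga$ with $m(D_u)\ge\delta$.
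\end{lemma}

\begin{proof}
Suppose it contains infinitely many. Their entries form an infinite subset of $\mathcal O$. By Lemma \ref{BrG} there are an embedding $\sigma$ and a sequence $u_n$ of these elements with $\|\sigma(u_n)\|\to\infty$. Divide each $\sigma(u_n)$ by its largest entry and pass to a subsequence converging to a matrix of rank one, with kernel $p$ and image $q$. Then $\sigma(u_n)\to q$ uniformly outside any neighborhood of $p$ in $\mathbb{P}^1(K)$.

Take $\xi$ from Lemma \ref{conj}, and neighborhoods $U_p,U_q$ of $p,q$. For large $n$, almost every $x\in D_{u_n}$ has $\xi(x)\in U_p$ or $\xi(u_nx)\in U_q$. Hence
\[
D_{u_n}\subset\xi^{-1}(U_p)\cup u_n^{-1}\xi^{-1}(U_q).
\]
The maps $u_n^{-1}$ have uniformly bounded derivatives and the fibers of $\xi$ are null. So the right side has measure less than $\delta$ if the neighborhoods are small, a contradiction.
\end{proof}

We will often use that $m(A\setminus u^{-1}A)\to0$ as $u\to1$ in $G$. Together with (\ref{dom1}) and Lemma \ref{finite}, this gives a separation condition of the type introduced by Bandt and Graf \cite{BG}: some neighborhood of the identity contains no element $f^{-1}g$ with $f\ne g$ in a common set $w^{-1}\Ga^*$.

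\begin{corollary}\label{discrete}
\begin{enumerate}
\item[(i)] The group $\Delta$ is discrete.
\item[(ii)] For each $R$, the number of $g\in w^{-1}\Ga^+$ with $d(i,gi)\le R$ is bounded uniformly in $w\in\Ga^+$.
\item[(iii)] $0<m(A)<1$.
\end{enumerate}
\end{corollary}

\begin{proof}
Parts (i) and (ii) follow from the separation condition. If $m(A)=1$, then $\Ga=\Delta$ is a finitely generated discrete group. Its limit set contains the support of $\nu$, which is all of $\partial\Hy$. Such a group is a lattice \cite[Chapter 10]{Bea}, contrary to (\ref{standing}).
\end{proof}

\section{Paths near the boundary and singularity}\label{sec3}

For $g\in G$ write $gi=a(g)+i\,t(g)$. We call $a(g)$ the \emph{position} and $t(g)$ the \emph{height} of $g$. Fix $C_0$ such that $\log C_0\ge d(i,si)$ for all $s\in S$ and
\[
m(\R\setminus[-C_0,C_0])<\tfrac12\min\{m(A),1-m(A)\}.
\]
The \emph{shadow} of $g$ is the interval $J(g)=[a(g)-C_0t(g),\,a(g)+C_0t(g)]$. Seen from $gi$, the set $gA$ has harmonic measure $m(A)$, and the Poisson kernel is at most $1/(\pi t(g))$. So there is $c>0$ such that
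\begin{equation}\label{shadow}
|J(g)\cap gA|\ge3c|J(g)|,\qquad |J(g)\setminus gA|\ge3c|J(g)|\qquad\text{for all }g\in G.
\end{equation}

\begin{definition}
A \emph{path} is a sequence of vertices $g_0,g_1,\ldots\in G$ with $g_j^{-1}g_{j+1}\in S$. It is \emph{rooted} if it lies in $w^{-1}\Ga^+$ for some $w\in\Ga^+$. A finite path $g_0,\ldots,g_N$ \emph{crosses} a bounded interval $W$ if $a(g_0)$ and $a(g_N)$ lie on opposite sides of the interior of $W$. Its \emph{loss} in $W$ is the set $(g_0A\setminus g_NA)\cap W$.
\end{definition}

Along a path the sets $g_jA$ decrease, consecutive heights differ by a factor of at most $C_0$, and $a(g_{j+1})\in J(g_j)$. In particular, the shadows of a path crossing $W$ cover $W$.

\begin{lemma}\label{cross}
Let $\gamma_n$ be paths crossing a fixed interval $W$. Suppose that the largest height of a vertex of $\gamma_n$ whose shadow meets $W$ tends to zero.
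\begin{enumerate}
\item[(i)] If $f_n$ is the first vertex of $\gamma_n$, then $\liminf|f_nA\cap W|\ge c|W|$.
\item[(ii)] Suppose there are vertices $g_n$ of $\gamma_n$ and elements $k_n\in g_n\Delta$ which stay in a compact subset of $G$. Then the loss of $\gamma_n$ in $W$ has measure at least $(c-o(1))|W|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $l_n$ be the last vertex of $\gamma_n$. Along a subsequence, the indicators of $f_nA$ and $l_nA$ have weak-$*$ limits $\phi$ and $\psi$ in $L^\infty(W)$. For an interval $W'\subset W$, the Vitali covering lemma gives disjoint shadows of vertices which meet $W'$ and have total length at least $|W'|/3$. They lie in an $o(1)$-neighborhood of $W'$. Every vertex $g$ satisfies $l_nA\subset gA\subset f_nA$, so (\ref{shadow}) gives
\[
\phi\ge c,\qquad\psi\le1-c\qquad\text{a.e. on }W.
\]
This proves (i). For (ii) we may assume $k_n\to k$. Then $g_nA=k_nA$ converges in measure to $kA$. Hence $\phi=1$ on $kA$ and $\psi=0$ off $kA$, and in both cases $\phi-\psi\ge c$.
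\end{proof}

A path loses nothing while it stays in one coset of $\Delta$, so we need to know what these cosets look like.

\begin{lemma}\label{cosets}
There is a constant $C_1\ge1$ with the following property. Call $k\in g\Delta$ a \emph{top} of the coset $g\Delta$ if
\[
|fi-a(k)|\le C_1t(k)\qquad\text{for all }f\in g\Delta .
\]
Suppose that $a(g_n)$ is bounded, $t(g_n)\le1$ and $d(i,g_n\Delta i)\to\infty$. Then, along a subsequence, one of the following holds:
\begin{enumerate}
\item[(a)] there are $v_n\in\Delta\setminus\{1\}$ with $g_nv_ng_n^{-1}\to1$;
\item[(b)] $g_n\Delta$ has a top $k_n$ with $t(k_n)\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\Delta$ is discrete and finitely generated. Hence there are a closed convex $\Delta$-invariant set $\mathcal C\supset\Delta i$ and a constant $D$ with two properties. First, $\partial\mathcal C$ lies within distance $D$ of $\Delta i$. Second, points of $\mathcal C$ whose distance from $\Delta i$ tends to infinity are moved by parabolic elements of $\Delta$ through distances tending to zero. If $\Delta$ is non-elementary, take a neighborhood of the Nielsen region. Its quotient is the union of a compact set and finitely many cusps \cite[Chapter 10]{Bea}. If $\Delta$ is elementary, take a disc, a neighborhood of an axis, or a horodisc.

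If $i\in g_n\mathcal C$ for infinitely many $n$, the second property gives (a). Otherwise let $\zeta_n$ be the point of $g_n\mathcal C$ nearest to $i$, and choose $k_n\in g_n\Delta$ with $d(k_ni,\zeta_n)\le D$. Then $d(i,\zeta_n)\to\infty$. By convexity, $g_n\mathcal C$ lies in the half-plane $U_n$ whose nearest point to $i$ is $\zeta_n$. This half-plane is far from $i$ and contains $g_ni$, so it is a Euclidean half-disc with bounded center and radius $r_n\to0$. The formula
\begin{equation}\label{cosh}
2\cosh d(i,a+it)=\frac{1+a^2+t^2}{t}
\end{equation}
shows that $\operatorname{Im}\zeta_n\ge r_n/2$ for large $n$. Therefore $e^{-D}r_n/2\le t(k_n)\le e^Dr_n$, and $U_n$ lies within Euclidean distance $(2+e^D)r_n$ of $a(k_n)$. This gives (b) with $C_1=2e^D(2+e^D)$.
\end{proof}

Call a bounded interval $W$ \emph{good} if $|W\setminus A|\le\frac c2|W|$. The point of the next lemma is that $\eta$ does not depend on $W$.

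\begin{lemma}\label{loss}
There is $\eta>0$ with the following property. For each good interval $W$ there is $\ep>0$ such that every rooted path which crosses $W$ and has all heights at most $\ep$ has loss of measure at least $\eta|W|$ in $W$.
\end{lemma}

\begin{proof}
Suppose the lemma is false. Then for each $\eta\in(0,c/4)$ there are a good interval $W$ and rooted paths $\gamma_n$ crossing $W$, with heights tending to zero and with loss less than $\eta|W|$. After shortening the paths, we may assume that the positions of their vertices are bounded.

We first keep $\eta$ and $W$ fixed, and pick an arbitrary vertex $g_n$ of each $\gamma_n$. By Lemma \ref{cross}(ii), $d(i,g_n\Delta i)\to\infty$. Suppose that case (a) of Lemma \ref{cosets} occurs along a subsequence, and put $u_n=(g_nv_n)g_n^{-1}$. By Lemma \ref{cross}(i) and the bound on the loss, $|g_nA\cap W|\ge(c-\eta-o(1))|W|$. Since $W$ is good and $u_n\to1$, (\ref{dom2}) gives
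\[
|D_{u_n}\cap W|\ge\Big(c-\eta-\frac c2-o(1)\Big)|W|\ge\Big(\frac c4-o(1)\Big)|W|.
\]
As $u_n\ne1$, this contradicts Lemma \ref{finite}. So only case (b) can occur. The vertices $g_n$ were arbitrary, so for large $n$ every coset of $\Delta$ met by $\gamma_n$ has a top, and the heights of these tops can be made uniformly as small as we wish.

Now let $\eta=1/n$. We obtain an interval $W_n$ and a rooted path, again called $\gamma_n$, which crosses $W_n$ with loss $\Omega_n$, where $|\Omega_n|<|W_n|/n$. For each coset met by $\gamma_n$ we fix a top of height at most $|W_n|/n$. By the Hardy--Littlewood maximal inequality there is $z_n$ in the middle third of $W_n$ such that
\begin{equation}\label{maximal}
|\Omega_n\cap V|\le\frac7n|V|\qquad\text{for every interval }V\ni z_n .
\end{equation}

Put $C_2=(1+C_0)C_1$. The shadows of a coset with top $k$ lie within distance $C_2t(k)$ of $a(k)$. Since $z_n$ lies in the shadow of some vertex, there is a top $k$ with $|a(k)-z_n|\le2C_2t(k)$. Let $k_n$ be a highest such top. Multiply all vertices and tops on the left by an affine map, so that $z_n=0$ and $t(k_n)=1$. This does not change quotients $f^{-1}g$. In the new coordinates $k_n$ is bounded, $W_n\supset[-n/3,n/3]$, and the shadows of $k_n\Delta$ lie in $[-3C_2,3C_2]$.

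Let $V=[4C_2,5C_2]$. We claim that the largest height of a vertex of $\gamma_n$ whose shadow meets $V$ tends to zero. Otherwise, along a subsequence, there are such vertices $g_n$ with $t(g_n)\ge\delta>0$. The top $k$ of $g_n\Delta$ satisfies $|a(k)|\le5C_2+C_2t(k)$. If $t(k)\ge5$, then $|a(k)|\le2C_2t(k)$, contrary to the choice of $k_n$. So $t(k)<5$, and it follows that $g_n$ and $u_n=k_n^{-1}g_n$ are bounded.

Let $f_n$ be a vertex of $\gamma_n$ in $k_n\Delta$, so that $f_nA=k_nA$. Inside $W_n$, the sets $f_nA$ and $g_nA$ differ by a subset of $\Omega_n$. Hence $m(A\,\triangle\,u_n^{-1}A)\to0$ by (\ref{maximal}). By (\ref{dom1}) and Lemma \ref{finite}, the sequence $u_n$ takes only finitely many values. So for large $n$ we have $u_nA=A$, that is, $f_nA=g_nA$. The sets $gA$ decrease along the path, so each step $s$ between $f_n$ and $g_n$ satisfies $sA=A$. Thus $g_n\in k_n\Delta$. This is impossible, because the shadow of $g_n$ meets $V$. The claim is proved.

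Lemma \ref{cross}(ii), applied to $V$ and $k_n$, now gives $|\Omega_n\cap V|\ge(c-o(1))|V|$. This contradicts (\ref{maximal}) for the interval $[0,5C_2]$.
\end{proof}

We can now rule out low crossings altogether. The losses force many vertices of such a crossing to be almost identical.

\begin{lemma}\label{nolow}
Let $x_0\in\R$ be a density point of $A$. For every sufficiently small $r>0$ there is $\ep>0$ such that no rooted path with all heights at most $\ep$ crosses $[x_0-2r,x_0-r]$ or $[x_0+r,x_0+2r]$.
\end{lemma}

\begin{proof}
Fix an odd integer $L$ with $(L-1)\eta>4$. Divide each of the two intervals into $2L+1$ equal parts. If $r$ is small, all the parts are good. Suppose that there are rooted paths $\gamma_n$, with heights tending to zero, which cross one of the two intervals. We may assume that they cross it in the same direction and, after erasing loops, that the vertices of each path are distinct.

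Let $W_1,\ldots,W_{L+1}$ be the odd-numbered parts, in the order of crossing. For large $n$, the path $\gamma_n$ contains disjoint subpaths $\gamma_n^1,\ldots,\gamma_n^{L+1}$, in this order, such that $\gamma_n^l$ crosses $W_l$ and has positions within $o(1)$ of $W_l$. Put
\[
\alpha_l(g)=\frac{|gA\cap W_l|}{|W_l|},
\]
and call $g$ \emph{flat} if $|\alpha_l(g)-\alpha_1(g)|\le\eta/4$ for all $l\le L$.

Suppose that $n$ is large and each $\gamma_n^l$, $l\le L$, has a flat vertex $f_l$. For even $l<L$, Lemma \ref{loss} gives $\alpha_l(f_{l-1})-\alpha_l(f_{l+1})\ge\eta$, and so $\alpha_1(f_{l-1})-\alpha_1(f_{l+1})\ge\eta/2$. Summing, we get $\alpha_1(f_1)-\alpha_1(f_L)\ge(L-1)\eta/4>1$, which is absurd. Along a subsequence there is therefore a fixed $l\le L$ such that $\gamma_n^l$ has no flat vertex. Its shadows cover $W_l$, so by (\ref{cosh})
\begin{equation}\label{sum}
\sum_{g\in\gamma_n^l}e^{-d(i,gi)}\ge c_1>0,
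\end{equation}
where $c_1$ does not depend on $n$.

Let $U$ be the bounded harmonic extension to $\Hy$ of the indicator of $A$. Let $\mathcal E$ be its Dirichlet measure, $d\mathcal E=|\nabla U|^2\,dx\,dy$. The Littlewood--Paley identity, transferred from the disc, gives
\begin{equation}\label{LP}
\int_\Hy e^{-d(i,\zeta)}\,d\mathcal E(\zeta)<\infty .
\end{equation}
Let $B_g$ be the hyperbolic ball of radius $1$ around $g^{-1}i$. By conformal invariance, $\mathcal E(B_g)$ is the Dirichlet integral, over the ball of radius $1$ around $i$, of the harmonic extension of the indicator of $gA$. There is $\kappa>0$ such that $\mathcal E(B_g)\ge\kappa$ whenever $g$ is not flat. Otherwise the indicators of $gA$, for a sequence of non-flat $g$, would have a weak-$*$ limit whose harmonic extension is constant. The limit itself would then be constant, and these $g$ would eventually be flat.

Let $N_n$ be the largest number of balls $B_g$, $g\in\gamma_n^l$, with a common point, and let $d_n=\min_{g\in\gamma_n^l}d(i,gi)$. Then $d_n\to\infty$. Since $d(i,g^{-1}i)=d(i,gi)$, (\ref{sum}) gives
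\[
\kappa c_1\le e\,N_n\int_{d(i,\zeta)\ge d_n-1}e^{-d(i,\zeta)}\,d\mathcal E(\zeta).
\]
By (\ref{LP}), $N_n\to\infty$. Let $g_*$ be one of $N_n$ vertices whose balls have a common point. For each of these vertices $g$, the element $gg_*^{-1}$ moves $i$ by at most $2$. So these elements lie in a fixed compact set. By the pigeonhole principle there are distinct $f_n,g_n\in\gamma_n^l$ with $u_n=g_nf_n^{-1}\to1$.

The subpath $\gamma_n^{L+1}$ comes after $f_n$. Hence Lemma \ref{cross}(i) gives $|f_nA\cap W_{L+1}|\ge(c-o(1))|W_{L+1}|$. As $W_{L+1}$ is good, (\ref{dom2}) yields
\[
|D_{u_n}\cap W_{L+1}|\ge\Big(\frac c2-o(1)\Big)|W_{L+1}|.
\]
This contradicts Lemma \ref{finite}.
\end{proof}

\begin{corollary}\label{gate}
Let $x_0,r$ be as in Lemma \ref{nolow}. There is $R$ with the following property. If an infinite rooted path has $|a(g_0)-x_0|\ge3r$, and $g_ji$ converges to a point of $(x_0-r,x_0+r)$, then $d(i,g_ji)\le R$ for some $j$.
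\end{corollary}

\begin{proof}
Take $\ep\le r/C_0$ as in Lemma \ref{nolow}. The path starts outside the box $\{|a-x_0|<3r,\ t<\ep\}$, and it stays in the box from some first index $j\ge1$ on. If $t(g_j)<\ep/C_0$, then $t(g_{j-1})<\ep$. In that case $|a(g_{j-1})-x_0|\ge3r$, and so $|a(g_j)-x_0|\ge2r$. The rest of the path would then give a crossing forbidden by Lemma \ref{nolow}. Thus $g_ji$ lies in the compact set $\{|a-x_0|\le3r,\ \ep/C_0\le t\le\ep\}$.
\end{proof}

The following proposition completes the proof of Theorem \ref{main}. The choice of $v$ in its proof is borrowed from Schief \cite{Sch}.

\begin{proposition}\label{last}
The assumptions \textup{(\ref{standing})} are contradictory.
\end{proposition}

\begin{proof}
Choose two density points of $A$ in $\R$, and $r$ so small that Lemma \ref{nolow} applies to both and the closed intervals of radius $3r$ around them are disjoint. Let $R$ serve for both points in Corollary \ref{gate}. By Corollary \ref{discrete}(ii) there is $v\in\Ga^+$ for which the finite set
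\[
F=\{g\in v^{-1}\Ga^+: d(i,gi)\le R\}
\]
has the largest possible cardinality. If $w\in\Ga^+v$, then $w^{-1}\Ga^+\supset v^{-1}\Ga^+$. By maximality, the corresponding set for $w$ is again $F$.

Let $Y_n=\lim_{l\to\infty}s_n^{-1}s_{n-1}^{-1}\cdots s_{n-l}^{-1}i$. Its law $\nu^-$ is the Furstenberg measure of the reversed walk, and so has no atoms. Hence the support of $v^{-1}\nu^-$ is infinite. For one of the two density points, which we call $x_0$, this support contains an infinite set $\mathcal Y\subset\R$ disjoint from $[x_0-3r,x_0+3r]$. Put $J=(x_0-r,x_0+r)$. Let $\mathcal V\subset L^1(J)$ be the span of the densities of the measures $g\nu|_J$, $g\in F$. It has finite dimension.

Suppose that $w\in\Ga^+v$ and $|a(w^{-1})-x_0|\ge3r$. The random walk started at $w^{-1}$ has limit distribution $w^{-1}\nu$. By Corollary \ref{gate}, it visits $F$ whenever its limit lies in $J$. The strong Markov property at the first visit to $F$ gives
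\begin{equation}\label{span}
w^{-1}\nu|_J=\sum_{g\in F}p_w(g)\,g\nu|_J
\end{equation}
with some coefficients $p_w(g)\ge0$. So the density of $w^{-1}\nu|_J$ belongs to $\mathcal V$.

Let $\varrho$ be the density of $\nu$ with respect to Lebesgue measure on $\R$. Almost surely, $X_0$ is a Lebesgue point of $\varrho$ with $\varrho(X_0)>0$, and $X_0\ne Y_0$. Fix a word in $S$ with product $v$. Given that the steps up to time $n$ end with this word, the pair $(X_n,Y_n)$ has law $\nu\times v^{-1}\nu^-$. By the ergodic theorem, almost surely every point in the support of this law is a limit of $(X_n,Y_n)$ along a subsequence on which $w_n\in\Ga^+v$. Fix a realization with all these properties.

Let $y\in\mathcal Y$, and choose a real $x^*\ne y$ in the support of $\nu$. Pass to a subsequence as above with $X_n\to x^*$ and $Y_n\to y$. Since $w_ni\to X_0$, the maps $w_n^{-1}$ shrink every compact subset of $(\Hy\cup\partial\Hy)\setminus\{X_0\}$ to spherical diameter zero. As $Y_n=w_n^{-1}Y_0$, it follows that $w_n^{-1}i\to y$ and $y_n:=w_n^{-1}\infty\to y$. In particular, (\ref{span}) applies to $w_n$ for large $n$.

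Let $b_n$ be the lower left entry of $w_n$. Then $|b_n|\to\infty$, because $t(w_n)=b_n^{-2}(1+y_n^2)^{-1}$ tends to zero. Using $w_nX_n=X_0$, we have
\[
\frac{d(w_nx)}{dx}=\frac1{b_n^2(x-y_n)^2},\qquad
w_nx-X_0=\frac{x-X_n}{b_n^2(x-y_n)(X_n-y_n)} .
\]
So on $J$ the derivative of $w_n$ is comparable to $b_n^{-2}$, and $w_nJ$ lies within distance $O(b_n^{-2})$ of $X_0$. Since $X_0$ is a Lebesgue point, $\varrho\circ w_n\to\varrho(X_0)$ in $L^1(J)$. The density of $b_n^2\,w_n^{-1}\nu$ on $J$ therefore satisfies
\[
\frac{\varrho(w_nx)}{(x-y_n)^2}\longrightarrow\frac{\varrho(X_0)}{(x-y)^2}\qquad\text{in }L^1(J).
\]
The space $\mathcal V$ is closed, so it contains $(x-y)^{-2}$ for every $y\in\mathcal Y$. These are infinitely many rational functions with distinct poles, and hence they are linearly independent on $J$. This contradicts $\dim\mathcal V\le\#F$.
\end{proof}

\bigskip
\noindent{\bf Applications to absolute continuity and boundaries.} Theorem \ref{main} and B\'enard's theorem together give the theorem stated in the introduction. Combining it with \cite[Theorem 1]{AC}, which gives absolute continuity for exponentially separated walks with $h>2\chi$, we obtain a complete criterion.

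\begin{corollary}
Let $\mu$ be finitely supported, non-elementary and exponentially separated. Then its Furstenberg measure is absolutely continuous if and only if $h>2\chi$.
\end{corollary}

Finally, if $(\partial\Hy,\nu)$ is the Poisson boundary of the walk, then $I(s_1;X_0)=h$ (see \cite{KV}). We saw in the proof of Lemma \ref{conj} that $I(s_1;X_0)=2\chi$ whenever $\nu$ is absolutely continuous. This gives the following extension of the singularity conjecture to groups that need not be discrete.

\begin{corollary}
Let $\mu$ be finitely supported and non-elementary. If $(\partial\Hy,\nu)$ is the Poisson boundary of $\mu$, then $\nu$ is singular.
\end{corollary}

\end{document}
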